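\documentclass[12pt]{article}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}

\title{The Drinfeld--Simpson theorem for surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction.}

Throughout this paper $G$ is a split semisimple simply connected group scheme
over $\bZ$, with a maximal torus $T$ and opposite Borel subgroups $B = TU$ and
$B^- = TU^-$. A \textit{relative surface} is a flat, projective, finitely
presented morphism $X \to S$ whose fibers have pure dimension 2 and no embedded
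points; we fix a relatively very ample $\cO(1)$. Our goal is to extend to
relative surfaces the theorem of Drinfeld and Simpson on $G$-bundles over curves.

That theorem, cf. \cite{DS}, says that a $G$-torsor on a smooth projective family
of curves acquires a reduction to $B$ after an \'etale base change, and hence
becomes Zariski locally trivial. It underlies the uniformization of the stack of
$G$-bundles by the affine Grassmannian. Baranovsky's functorial construction of
the Uhlenbeck compactification calls for a two-dimensional version in two places,
cf. Section 6.1 of \cite{Ba}. His second Chern class functor is constructed for
Zariski locally trivial torsors, and he conjectured that every torsor on a smooth
relative surface becomes such after an \'etale base change. His representation-free
definition of an effective localization needs a $B$-structure away from
codimension two whose $T$-bundle extends to the whole surface. We prove both
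statements, over any base and with singular fibers allowed.

\begin{theorem}\label{main}
Let $P$ be a $G$-torsor on a relative surface $X \to S$. Then the following hold
locally in the \'etale topology of $S$.

(a) $P$ is Zariski locally trivial. More precisely, $X$ is covered by complements
of relative divisors in linear systems $|\cO(n)|$, on each of which $P$ is trivial.

(b) There is a closed subscheme $Z \subset X$, finite over $S$, such that $P$ has
a $B$-reduction over $X \setminus Z$ whose $T$-torsor is induced from $\cO(1)$ by
a cocharacter.
\end{theorem}

For a single surface over an algebraically closed field, generic triviality of
$P$ is the theorem of de Jong, He and Starr \cite{dJHS}, i.e. the split case of
Serre's Conjecture II for function fields. We use it as an input. The passage
from one fiber to a family is the following statement.

\begin{theorem}\label{hensel}
Let $A$ be an excellent henselian local ring with infinite residue field $k$, and
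$P$ a $G$-torsor on a relative surface $X$ over $A$. If $P$ is trivial over the
residue field of every point of the closed fiber $X_k$, then (a) and (b) hold over
$A$ itself.
\end{theorem}

On a curve a sufficiently positive $B$-reduction is unobstructed, and this is the
argument of \cite{DS}. On a surface a reduction acquires more and more base points
as its degree grows, and positivity no longer kills the obstruction. Instead we
fiber $X$ by a pencil of curves and study the birational geometry of the space of
$B$-reductions along the fibers.

Let $C \to S$ be flat and projective with one-dimensional fibers, $S$ noetherian,
$\cO(1)$ relatively very ample, and $P$ a $G$-torsor on $C$. For a cocharacter
$\lambda$ let $L_\lambda$ be the $T$-torsor which assigns the line bundle
$\cO(-\langle \chi, \lambda \rangle)$ to a character $\chi$. Let
$Y_\lambda \to S$ be the scheme of $B$-reductions of $P$ with an identification of
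their $T$-torsor with $L_\lambda$. We write $\lambda \gg 0$ if
$\langle \alpha, \lambda \rangle$ is large for all simple roots $\alpha$.

\medskip
\noindent
\textbf{Definition.} Two schemes of finite type over a noetherian local ring $R$
are \textit{birational over $R$} if they contain isomorphic open subschemes which
are dense in the respective closed fibers. They are \textit{stably birational} if
this holds after multiplying them by affine spaces. A scheme is
\textit{(stably) rational over $R$} if it is (stably) birational to an affine space.

\begin{theorem}\label{rational}
For $\lambda \gg 0$ the smooth locus of $Y_\lambda \to S$ is dense in every fiber,
and the following holds for every noetherian local ring $R$ with a morphism
$\Spec R \to S$. If $P$ has some $B$-reduction over $C_R$, then $Y_\lambda$ is
stably rational over $R$.
\end{theorem}

In particular $Y_\lambda$ is stably rational over every field in which it has a
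point. This is the property of torsors under rational groups on which the patching
method of Harbater, Hartmann and Krashen rests, and it allows us to patch along
the base of the pencil. The same idea carries their local-global principle from
curves to surfaces. For a field $F$ containing a complete valued field $K$, let
$\mathcal{V}(F/K)$ be the set of rank one valuations of $F$ which either extend
the valuation of $K$ or are trivial on $K$.

\begin{theorem}\label{lgp}
Let $K$ be a complete discretely valued field and $F$ a finitely generated
extension of $K$ of transcendence degree 2. A $G$-torsor over $F$ which is trivial
over the completion $F_v$ for every $v \in \mathcal{V}(F/K)$ is trivial.
\end{theorem}

\bigskip
\noindent
Here is the plan of the paper. In Section 2 we prove Theorem \ref{rational}. We
show that the stable birational type of $Y_\lambda$ does not change when we vary
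$\lambda$, prescribe a jet of the reduction, or apply a suitable Hecke modification
to $P$. This reduces the question to a very unstable bundle, where there are
explicit coordinates. In Section 3 we patch over $\bP^1$ and obtain Zariski local
triviality. In Section 4 we extend a $B$-reduction across the finitely many fibers
where it is still undefined, and finish the proofs of Theorems \ref{main} and
\ref{hensel}. Theorem \ref{lgp} is proved in Section 5. In Section 6 we show that
Theorems \ref{main} and \ref{hensel} fail for $PGL_2$, and for simply connected
groups in dimension three.

\bigskip
\noindent
Let us compare these results with earlier work. For relative curves, \cite{DS} was
extended to singular fibers by Belkale and Fakhruddin \cite{BF}, and the question
answered by Theorem \ref{hensel} was studied by Gille, Parimala and Suresh
\cite{GPS} and recently by Bruneaux and Scavia \cite{BrS}. In dimension two,
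\cite{BF} shows that generically trivial torsors are Zariski locally trivial on a
reduced surface with smooth normalization over an algebraically closed field.

Up to the action of a torus, $Y_\lambda$ is a fiber of the Abel map on the space of
sections of $P/B$. The key step in \cite{dJHS}, and in its generalization by Zhu
\cite{Zh}, is the rational connectedness of such Abel fibers for homogeneous
fibrations of relative Picard number one, in characteristic zero. For the full flag
fibration Theorem \ref{rational} gives stable rationality, over the field or local
ring of definition and in any characteristic. Rationality of spaces of rational
curves in flag varieties is due to Kim and Pandharipande \cite{KP}. In
transcendence degree one, Theorem \ref{lgp} is known for all rational connected
groups by \cite{HHK1}, \cite{HHKP} and \cite{Me}, and our proof uses these
results. Local-global principles for abelian Galois cohomology of fields as in
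Theorem \ref{lgp} were studied in \cite{HKP}.

Several tools are borrowed. The use of the rank two bundles attached to simple
roots goes back to \cite{DS}. Dimension estimates for spaces of reductions, in the
spirit of Lemma \ref{free}, appear in \cite{Ho}. The coordinates in Lemma
\ref{unstable} are those used for monopole spaces in \cite{FKMM}. Lemma
\ref{exist} adapts an argument of \cite{BF}, and the successive approximation in
Sections 3 and 5 is modeled on \cite{HHK1}. We do not address the other conjectures
of \cite{Ba}, on algebraicity and closed embeddings of quasibundle functors.

\section{Borel reductions on a curve.}

\subsection{The basic affine space.}

Let $\alpha_i$, $i \in I$, be the simple roots, $\omega_i$ the fundamental weights,
$G_i \simeq SL_2$ the corresponding subgroups of $G$, and $Q_i = G_i U$. Since $G$
is simply connected, $T$ is the direct product of the groups
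$\alpha_i^\vee(\mathbb{G}_m)$. We will use three facts, all valid over $\bZ$.

\medskip
\noindent
(F1) The schemes $G/U$ and $G/Q_i$ are smooth and quasi-affine, with $G$ acting on
the left and $T$ on the right. Since $Q_i/U = \bA^2 \setminus 0$, the scheme $G/U$
is the complement of the zero section in an equivariant rank two vector bundle over
$G/Q_i$. The subgroup $\alpha_i^\vee(\mathbb{G}_m) \subset T$ acts trivially on
$G/Q_i$ and by scalars on the fibers.

\medskip
\noindent
(F2) For a semilocal ring $O$ the group $G(O)$ is generated by root subgroups,
cf. \cite{AS}, hence by the subgroups $G_i(O)$.

\medskip
\noindent
(F3) Let $v_i$ be the highest vector of the Weyl module of weight $\omega_i$, and
$M_i$ its quotient $B^-$-module with the two weights $\omega_i$ and
$\omega_i - \alpha_i$. Write $(\Delta_i(g), \Delta_i'(g))$ for the image of $gv_i$
in $M_i$. This gives a $(B^- \times T)$-equivariant map $G/U \to \bigoplus M_i$. The
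big cell $U^- \times T$ is the locus where no $\Delta_i$ vanishes. Let
$\Omega \subset G/U$ be the locus where at most one $\Delta_i$ vanishes, and
$\Omega' \subset \bigoplus M_i$ the locus where at most one $\Delta_i$ and no pair
$(\Delta_i, \Delta_i')$ vanishes. Both have complements of codimension $\geq 2$ in
every fiber. Denote by $U^-_h$ the product of the root subgroups for the roots
$-\alpha$ with $\hgt \alpha \geq h$. Then \textit{$\Omega \to \Omega'$ is a
$U^-_2$-torsor.}

Indeed, the locus where $\Delta_j \neq 0$ for all $j \neq i$ is the preimage of the
big cell of $G/Q_iT$. It is therefore the product
$$
U^-_{(i)} \times Q_i/U \times \prod_{j \neq i} \alpha_j^\vee(\mathbb{G}_m),
$$
where $U^-_{(i)}$ is generated by all negative root subgroups except that of
$-\alpha_i$. Here $(\Delta_i, \Delta'_i)$ are the coordinates on the second factor,
the $\Delta_j$ are the coordinates on the third, and the $\Delta_j'/\Delta_j$ are the
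coordinates on $U^-_{(i)}/U^-_2$.

\bigskip
\noindent
For a $G$-torsor $P$ and a $T$-torsor $L$ on any scheme, let $P_L$ and $P_{L,i}$ be
the twists of $G/U$ and $G/Q_i$. A section of $P_L$ is a $B$-reduction of $P$ with an
identification of its $T$-torsor with $L$. By (F1), $P_L$ is the complement of the
zero section in a rank two bundle over $P_{L,i}$. We denote by $E_{i,s}$ the pullback
of this bundle along a section $s$ of $P_L$ or of $P_{L,i}$. Twisting $L$ by a line
bundle through $\alpha_i^\vee$ does not change $P_{L,i}$, and tensors the rank two
bundle with the dual line bundle.

\medskip
\noindent
\textbf{Definition.} A \textit{gallery} is a finite sequence of sections of $P_L$ in
which any two consecutive terms have the same image in some $P_{L,i}$.

\subsection{Free sections.}

For the rest of this section $C \to S$ and $P$ are as in Theorem \ref{rational}.
Write $P_\lambda$, $P_{\lambda,i}$ when $L = L_\lambda$, and put
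$m_\alpha = \langle \alpha, \lambda \rangle$, $m_i = m_{\alpha_i}$. The schemes of
sections of $P_\lambda$ and $P_{\lambda,i}$ are quasi-affine and of finite type over
$S$. The first of them is $Y_\lambda$.

For a section $s$ of $P_\lambda$ let $N_s$ be the pullback of the vertical tangent
bundle. The bundles $N_s$ and $E_{i,s}$ are associated with the $B$-modules
$\mathfrak{g}/\mathfrak{u}$ and $\mathfrak{q}_i/\mathfrak{u}$. Since the simple
coroots form a basis of $\mathfrak{t}$, we have exact sequences
\begin{equation}\label{seq}
0 \to \cO \to E_{i,s} \to \cO(m_i) \to 0, \qquad
0 \to \bigoplus_i E_{i,s} \to N_s \to N'_s \to 0,
\end{equation}
where $N_s'$ is an iterated extension of the $\cO(m_\alpha)$ for the non-simple
positive roots. If $j$ is a section of $P_\lambda$ over a relative effective Cartier
divisor $\Sigma$, we write $Y_\lambda(j)$ for the scheme of sections extending $j$.
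For empty $\Sigma$ this is $Y_\lambda$.

\medskip
\noindent
\textbf{Definition.} A section $s$ over a fiber of $C \to S$ is \textit{$n$-free} if
$H^1(E_{i,s}(-n)) = 0$ for all $i$. This is an open condition.

\begin{lemma}\label{free}
Fix $n \geq 1$. For $\lambda \gg 0$ the following holds on every geometric fiber of
$C \to S$. If $\Sigma$ is empty or a Cartier divisor in $|\cO(n-1)|$, and $j$ is any
section over $\Sigma$, then the $n$-free sections are dense in $Y_\lambda(j)$. They
satisfy $H^1(N_s(-n)) = 0$.
\end{lemma}
\textit{Proof.} The last assertion follows from \eqref{seq}. Denote the fiber by $C$
and write $\chi(\cO(m)) = \delta m + \chi(\cO)$. Below, $c_1, c_2, c_3$ are constants
independent of $\lambda$, $j$ and the fiber. By deformation theory every irreducible
component $Y'$ of $Y_\lambda(j)$ has
$$
\dim Y' \geq \chi(N_s(-\Sigma)) \geq \delta \sum_{\alpha > 0} m_\alpha - c_1.
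$$

Fix $i$. The class of the first extension in \eqref{seq} defines a morphism $e$ from
$Y_\lambda$ to the affine space $H^1(\cO(-m_i))$. Consider the sequence
$0 \to \mathfrak{u}_s \to \ad P \to N_s \to 0$, in which $\mathfrak{u}_s$ is an
iterated extension of the $\cO(-m_\alpha)$, $\alpha > 0$. Its connecting map sends a
deformation of $s$ to the resulting deformation of the $B$-torsor. Hence the
differential of $e$ is, up to sign, the composition
$$
H^0(N_s) \to H^1(\mathfrak{u}_s) \to H^1(\cO(-m_i)).
$$
Its kernel has dimension at most
$$
h^0(\ad P) + \sum_{\alpha > 0,\ \alpha \neq \alpha_i} h^1(\cO(-m_\alpha))
\leq \delta \sum_{\alpha > 0,\ \alpha \neq \alpha_i} m_\alpha + c_2,
$$
because $h^0(\cO(-m)) \leq h^0(\cO)$ for $m \geq 0$. This bounds the fibers of $e$,
so the closure of $e(Y')$ has codimension at most $c_3$.

It remains to see that the extensions $E$ with $H^1(E(-n)) \neq 0$ have larger
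codimension. Let $\omega$ be the dualizing sheaf of $C$, which represents the functor
$H^1(\cdot)^*$. For large $m_i$, the space $H^1(E(-n))$ is the cokernel of the product
with the extension class, $H^0(\cO(m_i - n)) \to H^1(\cO(-n))$. If it is nonzero, the
class is orthogonal to the subspace
$$
\varphi \cdot H^0(\cO(m_i - n)) \subset H^0(\omega(m_i)) = H^1(\cO(-m_i))^*
$$
for some nonzero $\varphi \in H^0(\omega(n))$. As $\omega$ has no nonzero subsheaves of
finite length, the support of $\varphi$ contains an integral curve. Restricting forms
of degree $m_i - n$ to that curve, we see that this subspace has dimension at least
$m_i - n + 1$. Thus the classes in question lie in a closed subset of codimension at
least $m_i - n + 1 - h^1(\cO(-n))$, which exceeds $c_3$ for $\lambda \gg 0$. $\square$

\medskip
\noindent
We record some consequences for $\lambda \gg 0$. At a 1-free section $N_s$ is
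$0$-regular, so it is globally generated and has no $H^1$. Hence $Y_\lambda \to S$ is
smooth there, which proves the first assertion of Theorem \ref{rational}. Moreover, on
a geometric fiber the evaluation at any closed point is smooth at $s$. Counting
dimensions, we obtain:

\medskip
\noindent
$(*)$ \textit{On a geometric fiber, a general member of each component of $Y_\lambda$
avoids any given closed subset of $P_\lambda$ of fiberwise codimension $\geq 2$. At
finitely many given points it also avoids any given closed subset of fiberwise
codimension $\geq 1$.}

\subsection{Changing the degree and the jet.}

\begin{lemma}\label{change}
Fix $n \geq 2$. For $\lambda \gg 0$ the following holds for every noetherian local
ring $R$ with a morphism $\Spec R \to S$.

(a) $Y_\lambda$ and $Y_{\lambda + \alpha_i^\vee}$ are stably birational over $R$.

(b) If $\Sigma \subset C_R$ is a relative divisor in $|\cO(n-1)|$ and $j, j'$ are
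sections of $P_\lambda$ over $\Sigma$, then $Y_\lambda(j)$ and $Y_\lambda(j')$ are
birational over $R$.
\end{lemma}
\textit{Proof.} (a) Let $W$ be the scheme of those sections $s$ of $P_{\lambda,i}$ for
which $H^1(E_{i,s}(-1)) = 0$ on the fibers. For such $s$ the bundles $E_{i,s}$ and
$E_{i,s}(1)$ are globally generated and have no $H^1$, so their sections form two vector
bundles over $W$. The preimages of $W$ in $Y_\lambda$ and $Y_{\lambda + \alpha_i^\vee}$
are the open subsets of nowhere vanishing sections in these bundles. They are dense in
every fiber over $W$, since the rank is two and the curve has dimension one. By Lemma
\ref{free}, applied to 1-free and 2-free sections, they are also dense in the closed
fibers of $Y_\lambda$ and $Y_{\lambda + \alpha_i^\vee}$. Since $W$ is quasi-affine, it has
an affine open subset which contains the generic points of its closed fiber and over
which both bundles are trivial. This proves (a).

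(b) The scheme $\Sigma$ is semilocal, so $B$-torsors on it are trivial. After
trivializing $P$ and $L_\lambda$ over $\Sigma$, we can represent $j$ and $j'$ by elements
of $G(\cO_\Sigma)$. By (F2) they are joined by a gallery, so we may assume that they have
the same image $\bar\jmath$ in $P_{\lambda,i}$.

Let now $W$ be the scheme of sections $s$ of $P_{\lambda,i}$ which extend $\bar\jmath$ and
satisfy $H^1(E_{i,s}(-n)) = 0$. Then $E_{i,s}(-\Sigma)$ is globally generated and has no
$H^1$. The sections of $E_{i,s}$ extending $j$, and those extending $j'$, form two torsors
under the same vector bundle on $W$. They become isomorphic over an affine open subset
containing the generic points of the closed fiber of $W$. In both torsors the nowhere
vanishing sections are fiberwise dense. These are the preimages of $W$ in $Y_\lambda(j)$
and $Y_\lambda(j')$, which are dense in the closed fibers by Lemma \ref{free}. $\square$

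\subsection{Stable rationality.}

For a $B^-$-torsor $P^-$ and a positive root $\alpha$, let $\cK_\alpha$ be the line
bundle associated with $P^-$ and the character $-\alpha$.

\begin{lemma}\label{unstable}
Let $S = \Spec R$ be local. Suppose that $P$ is induced from a $B^-$-torsor $P^-$ such that
$H^1(\cK_\alpha) = 0$ on the closed fiber for all $\alpha > 0$. Then $Y_\lambda$ is
rational over $R$ for $\lambda \gg 0$.
\end{lemma}
\textit{Proof.} Twist the construction (F3) by $P^-$ and $L_\lambda$. The twist of
$\bigoplus M_i$ is the vector bundle
$\bigoplus_i (P^- \times^{B^-} M_i)(\langle \omega_i, \lambda \rangle)$. For
$\lambda \gg 0$ it is globally generated and has no $H^1$. Its sections form an affine
space over $R$, and those taking values in the twist of $\Omega'$ form an open subscheme
$W$ with nonempty closed fiber. By $(*)$ the open subscheme $Y^\circ \subset Y_\lambda$
of sections with values in the twist of $\Omega$ is dense in the closed fiber.

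Factor $\Omega \to \Omega'$ through the quotients $U^-_h \backslash \Omega$. The group
$B^-$ acts on $U_h^-/U^-_{h+1}$ through $T$, so after twisting each step is a torsor under
the pullback of $\bigoplus_{\hgt \alpha = h} \cK_\alpha$. These bundles have no $H^1$ after
any affine base change. Therefore $Y^\circ \to W$ is a composition of torsors under vector
groups, and over an affine open subset of $W$ it is a product with an affine space.
$\square$

\bigskip
\noindent
\textit{Proof of Theorem \ref{rational}.} Let $2\rho^\vee$ be the sum of the positive
coroots. If $\lambda \gg 0$, we can pass from $\lambda$ to $\lambda + 2\rho^\vee$ by adding
simple coroots one at a time, without leaving the range of Lemma \ref{change}(a). This can
be repeated, and the required bound on $\lambda$ does not depend on $R$. So it suffices to
treat $S = \Spec R$, with $\lambda$ as large as we please in terms of all the choices made
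below. By assumption $P$ is induced from a $B^-$-torsor $P^-$.

\textit{A Hecke modification.} Choose a relative divisor $H \in |\cO(a)|$ for some $a > 0$.
As $H$ is semilocal, it has an affine neighborhood $C_1$ on which $P^-$ and $\cO(1)$ are
trivial and $H$ has an equation $z$. For $m > 0$ put $\tau = (2\rho^\vee)(z^{-m})$ and
$n_\alpha = 2m \hgt \alpha$. Glue the restrictions of $P^-$ and $L_\lambda$ to
$C \setminus H$ with the trivial torsors on $C_1$ by means of $\tau$, so that a section
$gU$ in the old trivializations becomes $\tau g \tau^{-1} U$ in the new ones. We obtain a
$G$-torsor $P'$ with a $B^-$-reduction whose line bundles are $\cK_\alpha(n_\alpha H)$, and
the $T$-torsor $L_{\lambda'}$ with $\lambda' = \lambda + 2am\rho^\vee$. Fix $m$ so large that
Lemma \ref{unstable} applies to $P'$. Then the scheme $Y'$ of sections of $P'_{\lambda'}$ is
rational over $R$.

On the big cell $U^- \times T$, with root coordinates $x_\alpha$ on $U^-$, the change of
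trivializations is
\begin{equation}\label{hecke}
(x_\alpha, t) \mapsto (z^{n_\alpha} x_\alpha, t).
\end{equation}
Let $\Sigma = lH$ with $l \geq \max n_\alpha$, and let $ev$ denote the restriction of sections
of $P'_{\lambda'}$ to $\Sigma$. Let $J$ be the scheme of sections of the big cell over
$\Sigma$, and $J_0 \subset J$ the closed subscheme where $x_\alpha$ is divisible by
$z^{n_\alpha}$ for all $\alpha$. The rings $\cO_\Sigma$ and $\cO_\Sigma/z^{n_\alpha}$ are free
over $R$, so $J$ and $J_0$ are open in affine spaces over $R$, with nonempty closed fibers.
Put $Y_1 = ev^{-1}(J)$ and $Y_0 = ev^{-1}(J_0)$.

By $(*)$ the open subscheme $Y_1 \subset Y'$ is dense in the closed fiber, so it is rational.
By \eqref{hecke}, $Y_0$ is isomorphic to the open subscheme of $Y_\lambda$ formed by the
sections which lie in the big cell along $H$. Again by $(*)$, it is birational to $Y_\lambda$.

\textit{Comparison of $Y_0$ and $Y_1$.} Consider the two morphisms
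$$
Y_0 \times_R J \ \longrightarrow\ J_0 \times_R J \ \longleftarrow\ J_0 \times_R Y_1.
$$
Let $R'$ be the local ring of $J_0 \times_R J$ at the generic point $\xi$ of its closed fiber.
The projections define two sections $j, j'$ over $\Sigma_{R'}$, and over $R'$ the two schemes
become $Y'(j)$ and $Y'(j')$. These are birational over $R'$ by Lemma \ref{change}(b) for $P'$,
with $n = al + 1$.

By Lemma \ref{free} the $n$-free sections are dense in every fiber of $ev$, and $ev$ is smooth
at them since $H^1(N_s(-\Sigma)) = 0$. Hence all generic points of the closed fibers of
$Y_0 \times_R J$ and $J_0 \times_R Y_1$ lie over $\xi$. They are therefore in bijection, with
isomorphic local rings. The second scheme is rational over $R$, so there is exactly one such
point. The isomorphism of local rings spreads out to open neighborhoods. Thus $Y_0 \times_R J$
is rational and $Y_\lambda$ is stably rational. $\square$

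\subsection{Existence of a reduction.}

\begin{lemma}\label{exist}
Let $C$ be a one-dimensional projective scheme over an infinite field. A $G$-torsor $P$ on $C$
which is trivial over the residue field of every point has a $B$-reduction.
\end{lemma}
\textit{Proof.} Suppose first that $C$ is reduced, and let $x$ be one of its finitely many
non-regular points. By Hensel's lemma $P$ is trivial over $\widehat{\cO}_x$. This ring is open
in the product of the local fields $F_y$ at the points $y$ of the normalization above $x$. So
the $\widehat{\cO}_x$-points of the big cell form a nonempty open subset of
$\prod_y (P/B)(F_y)$. At the generic points of $C$ the fibers of $P/B$ are split flag
varieties, which satisfy weak approximation. Hence $P/B$ has a rational section which is
integral over every such $\widehat{\cO}_x$, and therefore regular at $x$. It extends over the
regular points by properness.

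In general let $\mathcal{I}$ be the nilradical. By Theorem \ref{rational} for $C_{red}$, the
scheme $Y_\lambda$ has a rational point for all $\lambda \gg 0$. The normal bundle $\Theta$ of
the corresponding section of $P/B$ is an iterated extension of the $\cO(m_\alpha)$,
$\alpha > 0$. For $\lambda \gg 0$ all groups
$H^1(\Theta \otimes \mathcal{I}^r/\mathcal{I}^{r+1})$ vanish, so the section extends to $C$.
$\square$

\section{Zariski local triviality.}

In this section $(A, \fm)$ is a complete noetherian local ring with infinite residue field $k$,
and $\eta$ is the generic point of $\bP^1_k$, with residue field $k(t)$.

\subsection{Patching on the projective line.}

For a nonempty affine open $V \subset \bP^1_k$ let $A_V$ be the ring of functions on $V$ in the
$\fm$-adic formal completion of $\bP^1_A$. For a closed point $p$ let $A_p$ be the complete
local ring of $\bP^1_A$ at $p$, and let $t_p \in A_p$ lift a uniformizer of $\bP^1_k$ at $p$.
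Denote by $A_p^\circ$ the $\fm$-adic completion of $A_p[1/t_p]$. This is a local ring whose
residue field is the completion $k(t)_p$, and it receives a map from every $A_V$.

\begin{prop}\label{patch}
Let $Y \to \bP^1_A$ be quasi-affine and of finite type. Suppose that $Y$ is stably rational over
every $A_p$, and over the localization at $\eta$ of some $A_V$. Let $\Pi$ be a finite set of
closed points and $Y^* \subset Y_\eta$ a dense open subset. Then $Y$ has a section over a Zariski
neighborhood of $\Pi \cup \{\eta\}$ in $\bP^1_A$, with value at $\eta$ in $Y^*$.
\end{prop}
\textit{Proof.} By a \textit{chart} over a ring we mean an open embedding into $Y$ of an open
subscheme of $\bA^b$. We may replace $Y$ by $Y \times \bA^a$ and shrink $V$. So we can assume
that $V \cap \Pi = \emptyset$, that there is a chart $\phi$ over $A_V$ with nonempty fiber at
$\eta$, and that for each of the finitely many $p \notin V$ there is a chart $\phi_p$ over $A_p$
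with nonempty closed fiber. For $p \in V$ let $\phi_p$ be the pullback of $\phi$. Since $Y_\eta$
is geometrically irreducible, all charts have the same dimension $b$, and
$\psi_p = \phi_p^{-1} \phi$ is a birational automorphism of $\bA^b$ over $A_p^\circ$.

\textit{The solution modulo $\fm$.} For $p \in \Pi$, the $(A_p/\fm A_p)$-points of the domain of
$\phi_p$ form a nonempty open subset of $k(t)_p^b$, because $k$ is infinite. Such a subset is
Zariski dense. By weak approximation we can choose $\bar{x} \in k(t)^b$ in the domains of $\phi$
and of all $\psi_p$, so that $\phi(\bar{x}) \in Y^*$ and $\bar{x}_p = \psi_p(\bar{x})$ lies in
this open subset for $p \in \Pi$. Shrink $V$ once more, so that $\bar{x}$ maps $V$ into the
domain of $\phi$ and so that some point $p_0$ lies outside $V \cup \Pi$. From now on $p$ runs
over the complement of $V$.

Choose integers $n_p \geq 0$, with $n_p = 0$ for $p \in \Pi$, such that $t_p^{n_p}\bar{x}_p$ is
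integral. Put
$$
M = A_V^b \oplus \bigoplus_p t_p^{-n_p} A_p^b, \qquad M^\circ = \bigoplus_p (A_p^\circ)^b.
$$
We want to lift $(\bar{x}, \bar{x}_p)$ to a solution $(x, x_p) \in M$ of the equations
\begin{equation}\label{glue}
\psi_p(x) - x_p = 0 \quad \textrm{in } (A_p^\circ)^b.
\end{equation}
The left hand side is defined for every lift, since $A_p^\circ$ is local.

\textit{Successive approximation.} Let $d\psi_p \in GL_b(k(t)_p)$ be the Jacobian matrix at
$\bar{x}$. The linearization of \eqref{glue} is
$$
\ell: M/\fm M \to M^\circ/\fm M^\circ, \qquad (\xi, \xi_p) \mapsto (d\psi_p(\xi) - \xi_p).
$$
Its cokernel is $H^1$ of the vector bundle on $\bP^1_k$ which is trivial over $V$ and is given at
$p$ by the lattice $(d\psi_p)^{-1} t_p^{-n_p} (A_p/\fm A_p)^b$. By increasing $n_{p_0}$ we make
$\ell$ surjective. Suppose that \eqref{glue} holds modulo $\fm^r$, $r \geq 1$. By Taylor's
formula, a correction from $\fm^r M$ changes the left hand side modulo $\fm^{r+1}$ by its image
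under the linearization. So we can make \eqref{glue} hold modulo $\fm^{r+1}$. As $M$ is
$\fm$-adically complete, in the limit we get a solution.

\textit{Algebraization.} Embed $Y$ as a locally closed subscheme in a vector bundle $\mathcal{E}$
on $\bP^1_A$. We have a point $y = \phi(x) \in Y(A_V)$, and points $y_p = \phi_p(x_p) \in Y(A_p)$
for $p \in \Pi$. For the other $p$, the section $y_p = \phi_p(x_p)$ is defined outside a closed
subscheme of $\Spec A_p$ which does not contain the prime $\fm A_p$. This subscheme is finite over
$A$. An affine coordinate satisfies a monic equation on it, so by Hensel's lemma it lies in a
relative divisor $D_p \subset \bP^1_A$ meeting $\bP^1_k$ only at $p$.

Let $D$ be a large multiple of $\sum D_p$. Then $y$ and the $y_p$ are sections of
$\mathcal{E}(D)$ over $A_V$ and the $A_p$ which agree over the $A_p^\circ$. Modulo each $\fm^r$
they glue to a section over $\bP^1_{A/\fm^r}$. By the theorem on formal functions they come from
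a section of $\mathcal{E}(D)$ over $\bP^1_A$. Near $\Pi \cup \{\eta\}$ it is a section of
$\mathcal{E}$, and it lies in $Y$ by faithful flatness of completion. $\square$

\subsection{A pencil of curves.}\label{pencil}

We now prove part (a) of Theorem \ref{hensel} for complete $A$. Let $\Phi \subset X_k$ be a finite
set of closed points meeting every irreducible component. Since $k$ is infinite, there are sections
$f_0, f_1$ of $\cO(1)$ whose common zero scheme $\Gamma$ is finite over $A$ and misses $\Phi$. Let
$$
\widetilde{X} = \{u_0 f_1 = u_1 f_0\} \subset X \times \bP^1, \qquad
f: \widetilde{X} \to \bP^1_A.
$$
The projection $\widetilde{X} \to X$ is an isomorphism over $X \setminus \Gamma$. No member of the
pencil contains a component of the geometric closed fiber of $X$, since $\Gamma$ is finite. As that
fiber has no embedded points, $f$ is flat with fibers of pure dimension one. Apply Theorem
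\ref{rational} to $f$ and the pullbacks of $P$ and $\cO(1)$, and fix $Y = Y_\lambda$ with
$\lambda \gg 0$.

Let $p$ be any point of $\bP^1_k$, closed or generic. By Lemma \ref{exist}, $P$ has a $B$-reduction
over $f^{-1}(p)$. So $Y_p$ is stably rational over the infinite field $k(p)$, and has a rational
point at which $Y \to \bP^1_A$ is smooth. For closed $p$ this point lifts to $A_p$. For $p = \eta$
it extends to a section of the smooth locus over some $V$, which then lifts to $A_V$. A second
application of Theorem \ref{rational} shows that \textit{$Y$ satisfies the hypotheses of Proposition
\ref{patch}}.

Taking $\Pi = f(\Phi)$ we obtain a $B$-reduction of $P$ on a neighborhood of $\Phi$ in $X$. Torsors
under $B$ are trivial over semilocal rings, so $P$ is trivial on a smaller neighborhood. By prime
avoidance that neighborhood contains the complement of a hypersurface section missing $\Phi$. This
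section is a relative divisor, as $\Phi$ meets all components of $X_k$. Since $\Phi$ can contain any
given closed point of $X$, these complements cover $X$. $\square$

\section{$B$-structures away from a finite set.}

A section of $Y$ given by Proposition \ref{patch} is a $B$-reduction defined outside finitely many
fibers of $f$. A second section can be found near those fibers. We join the two by a gallery and
then shorten the gallery until they agree.

\subsection{Galleries.}

Call two flags \textit{almost opposite} if their relative position has length at least $N - 1$,
where $N$ is the length of the longest element of the Weyl group. The flags almost opposite to $B^-$
form the open subset $\Omega/T \subset G/B$.

\begin{lemma}\label{gallery}
Let $P$ be a $G$-torsor on a scheme. Two sections of $P/U$ whose flags are almost opposite at every
point are joined by a gallery.
\end{lemma}
\textit{Proof.} Let $\mathcal{A} \subset G/B^- \times G/B$ be the open subscheme of almost opposite
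pairs. Choose Weyl group elements $w_0, \ldots, w_N = 1$, starting with the longest one, such that
each $w_l^{-1} w_{l+1}$ is a simple reflection. On the open orbit $G/T \subset \mathcal{A}$ define
equivariant maps to $G/B$ by $b_l(gB^-, gB) = g w_l B$.

These maps extend to $\mathcal{A}$. Indeed, by (F3) the morphisms
$G \times (G_iB/B) \to \mathcal{A}$, $(g, z) \mapsto (gB^-, gz)$, are smooth and jointly surjective.
If $z = uB$ with $u$ in the root subgroup of $-\alpha_i$, then $b_l$ takes the value $g u w_l B$. The
map $u \mapsto u w_l B$ to the $G_i$-orbit $G_i w_l B/B \simeq \bP^1$ is either constant or the
standard embedding of $\bA^1$. In both cases it extends to $G_iB/B \simeq \bP^1$ over $\bZ$, and the
extensions descend to $\mathcal{A}$. By density, $b_0$ and $b_N$ are the two projections, and $b_l$,
$b_{l+1}$ have the same image in some $G/Q_iT$.

The pullback by $b_l$ of an equivariant line bundle agrees on $G/T$ with one coming from the second
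factor. The two differ by an integral combination of the boundary divisors $\Delta_i = 0$, whose line
bundles are also products of equivariant bundles from the two factors. Applying the $b_l$ to our
sections of $P/U$, we therefore get a chain of $B$-reductions with trivial $T$-torsors.

We lift this chain to $P/U$, starting with the first section. If $s$ lifts one term, the next term is
a trivial line subbundle of some $E_{i,s}$, and we choose a generator. The last lift differs from the
second section by a section of $T = \prod \alpha_i^\vee(\mathbb{G}_m)$, which takes $|I|$ more steps.
$\square$

\subsection{Shortening a gallery.}

Keep the notation of Section \ref{pencil}. Call a $T$-torsor on $\widetilde{X}$ \textit{standard} if
its line bundles lie in the group generated by the pullbacks of $\cO_X(1)$ and $\cO_{\bP^1}(1)$. The
product $\mathcal{H}$ of these two pullbacks is ample. Let $D \subset \widetilde{X}$ be the preimage
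of a nonempty relative divisor in $\bP^1_A$. Let $R$ be the semilocal ring of $\widetilde{X}$ at the
generic points of $D_k$, let $d \in R$ be an equation of $D$, and put $\Lambda = R[1/d]$. Note that
$d$ is a non-zero-divisor in the Jacobson radical of $R$, and that $\Spec R$ misses every closed
subset which is finite over $A$.

\begin{lemma}\label{shorten}
Let $L$ be standard and let $s_0$ be a section of $P_L$ over
$X^\circ = \widetilde{X} \setminus (D \cup Z)$, with $Z$ closed and finite over $A$. Trivialize $L$
over $R$, and suppose that there is a gallery $s_0, \ldots, s_n$ over $\Lambda$ such that $s_n$
extends over $R$. Then for some standard $L'$ there is a section of $P_{L'}$ outside a closed subset
finite over $A$.
\end{lemma}
\textit{Proof.} We use induction on $n$. If $n = 0$ then $s_0$ extends to a neighborhood of the
generic points of $D_k$. The complement of its new domain has finite closed fiber, so it is finite
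over $A$.

Let $n > 0$ and let $s_0, s_1$ have the same image in $P_{L,i}$. Then $s_1$ is a nowhere vanishing
section $v$ over $\Lambda$ of the rank two bundle $E = E_{i,s_0}$ on $X^\circ$. Extend $E$ to a
coherent sheaf $\overline{E}$ on $\widetilde{X}$. After twisting by a multiple of $D$ we may assume
that $v$ comes from a section of $\overline{E}$ over $R$. Let $r$ be a large integer. For a suitable
large $m$ there is a section $h$ of $\mathcal{H}^m$, invertible over $R$, such that $hv$ comes from a
global section $v_0$ of $\overline{E} \otimes \mathcal{H}^m$, and such that
$\overline{E}(-rD) \otimes \mathcal{H}^m$ is globally generated. Put $v' = v_0 + w$, where $w$ is a
section of the latter sheaf whose reduction modulo $\fm$ is general. Since $E$ has rank two and $k$
is infinite, $v'$ has finitely many zeros on the surface $X_k^\circ$.

Torsors under $U$ over $\Lambda$ are trivial, so we can fix a trivialization of $P$ over $\Lambda$ in
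which $s_1$ is the unit coset. Then $E_\Lambda = \Lambda^2$, $v = (1, 0)$ and
$$
v'/h = (1 + a, b), \qquad a, b \in d^{\,r - r_0} R,
$$
with $r_0$ independent of $r$. For $r > r_0$ the element $1 + a$ is a unit, and we can define an
automorphism of $P_\Lambda$ by
$$
\gamma = \begin{pmatrix} 1 + a & 0 \\ b & (1+a)^{-1} \end{pmatrix} \in G_i(\Lambda).
$$
It sends $v$ to $v'/h$. The automorphism scheme of $P_R$ is affine and of finite type over $R$. In our
trivialization its finitely many coordinates are polynomials over $\Lambda$ in the coordinates of $G$,
and their values at the identity lie in $R$. Hence for large $r$ their values at $\gamma$ lie in $R$
as well, i.e. $\gamma$ extends to an automorphism of $P_R$.

As $v'$ has no zeros on $\Spec \Lambda$, the closure of its zero locus in $X^\circ$ contains no generic
point of $D_k$. So the union $Z'$ of that closure with $Z$ has finite closed fiber, and is finite over
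$A$. Outside $D \cup Z'$ we can view $v'$ as a section $s_0'$ of $P_{L'}$, where $L'$ is the twist of
$L$ by $\mathcal{H}^{-m}$ through $\alpha_i^\vee$. If we use $h$ to trivialize $L'$ over $R$, then
$s_0' = \gamma s_1$ over $\Lambda$. The gallery $\gamma s_1, \ldots, \gamma s_n$ is shorter, and its
last term extends over $R$. $\square$

\subsection{End of the proofs.}

\textit{Proof of Theorem \ref{hensel}.} Assume first that $A$ is complete. Only (b) remains to be
proved. By Proposition \ref{patch}, $Y$ has a section $y_1$ near $\eta$. Let $\Pi$ be the finite set of
closed points where it is not defined. If $\Pi$ is empty, $y_1$ is a reduction over all of
$\widetilde{X}$. Otherwise let $Y^* \subset Y_\eta$ be the open subset of sections which are everywhere
almost opposite to $y_1(\eta)$. It is dense by $(*)$. So Proposition \ref{patch} gives a section $y_2$
near $\Pi \cup \{\eta\}$ with $y_2(\eta) \in Y^*$.

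Let $\Xi \subset \bP^1_A$ be the set of points where one of $y_1, y_2$ is undefined, or where they fail
to be almost opposite somewhere on the fiber. It is closed and misses $\eta$, so it is finite over $A$.
Since $A$ is henselian, $\Xi = \Xi' \sqcup \Xi''$ with $\Xi', \Xi''$ closed and $\Xi'_k = \Pi$. Choose a
relative divisor $D_0 \supset \Xi'$ which meets $\bP^1_k$ only in $\Pi$, and put $D = f^{-1}(D_0)$. Then
$y_1$ is defined on $\widetilde{X} \setminus D$ and $y_2$ is defined over $R$. The image of
$\Spec \Lambda$ in $\bP^1_A$ misses $\Xi'$. It also misses $\Xi''$, since its points specialize to
$\Pi$. Thus the two sections are almost opposite over $\Lambda$, and Lemmas \ref{gallery} and
\ref{shorten} apply.

In either case we have a $B$-reduction with standard $T$-torsor outside a closed subset of
$\widetilde{X}$ finite over $A$. Restrict it to $X \setminus \Gamma$. There the pullback of
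$\cO_{\bP^1}(1)$ is isomorphic to $\cO_X(1)$, so we get (b), with $Z$ the union of $\Gamma$ and the
image of that subset.

For general $A$ we apply this to the completion. The equations of the divisors and of $Z$, the
trivializations and the reduction are finitely presented data. By the Artin--Popescu approximation
theorem \cite{Po}, over an excellent henselian local ring there are such data with the same reduction
modulo $\fm$. It can be checked on the closed fiber that the divisors are relative divisors with empty
intersection and that $Z$ is finite. $\square$

\bigskip
\noindent
\textit{Proof of Theorem \ref{main}.} By noetherian approximation we may assume that $S$ is affine and of
finite type over $\bZ$. The strict henselization $A$ at a closed point is excellent, and its residue field
$k$ is algebraically closed. The residue fields of $X_k$ are finitely generated over $k$, of transcendence
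degree at most 2. Every $G$-torsor over such a field is trivial: by \cite{St} and \cite{BoS} in
transcendence degree 1, and by Corollary 1.5 of \cite{dJHS} in transcendence degree 2. So Theorem
\ref{hensel} applies. Its conclusions spread out to an \'etale neighborhood of the closed point, and these
neighborhoods cover $S$. $\square$

\section{Function fields of surfaces.}

To prove Theorem \ref{lgp} we need the following results on function fields in one variable.

\medskip
\noindent
(P1) Let $K'$ be complete for a rank one valuation and let $F'$ be the function field of a curve over $K'$.
A torsor under a rational connected linear group over $F'$ is trivial if it is trivial over $F'_u$ for all
$u \in \mathcal{V}(F'/K')$. This is a case of the main theorem of \cite{Me}.

\medskip
\noindent
(P2) Let $K$ be complete discretely valued, with uniformizer $\pi$, and let $F_1 = K(t)$. Suppose that a
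smooth $F_1$-variety has a point in the completion at every $w \in \mathcal{V}(F_1/K)$. By Theorem 3.1 of
\cite{HHKP} and Proposition 5.8 of \cite{HHK2}, it then has points over all the patches of some regular
projective model $\mathcal{C}$ of $F_1$.

We recall what this means, cf. Section 3 of \cite{HHK2}. There is a finite set of closed points $p$ of the
closed fiber $\mathcal{C}_0$, which meets every component and contains all intersection points of components.
Its complement is a disjoint union of irreducible affine curves $V$. Let $R_p$ be the complete local ring at
$p$, and $R_V$ the $\pi$-adic completion of the ring of functions regular along $V$. The patches are their
fraction fields $F_p$ and $F_V$. A branch $\wp$ of $\mathcal{C}_0$ at $p$ lies on the closure of a unique $V$,
and defines a complete discrete valuation ring $R_\wp$ whose fraction field $F_\wp$ contains $F_p$ and $F_V$.
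The field $F_p$ is dense in the product of the $F_\wp$ over the branches at $p$. Finally, $F_1$ is the inverse
limit of this connected system of fields.

\bigskip
\noindent
\textit{Proof of Theorem \ref{lgp}.} Choose $t \in F$ transcendental over $K$, and let $C$ be the regular
projective curve over $F_1 = K(t)$ with function field $F$. Its closed points define valuations in
$\mathcal{V}(F/K)$. Hence the given torsor extends to a torsor $P$ on $C$: we extend it to an open subset and
glue in trivial torsors at the remaining points. By properness $P/B$ has a section over each complete local
ring of $C$, so $P$ is trivial at every closed point.

\textit{Local points.} Let $K'$ be the completion of $F_1$ at some $w \in \mathcal{V}(F_1/K)$. We claim that
$P$ is trivial over every residue field of $C_{K'}$. A closed point lies either over a closed point of $C$, or
over its generic point. In the second case its residue field is a complete valued extension of $K'$ containing
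$F$, so it contains some $F_v$ with $v \in \mathcal{V}(F/K)$. For the residue field $F'$ at a generic point we
use (P1). If $u$ extends $w$, then $F'_u$ again contains some $F_v$. If $u$ is trivial on $K'$, it has a center
at a closed point of $C_{K'}$, and $P$ is trivial over $F'_u$ by Hensel's lemma. This proves the claim.

Let $Y$ be the smooth locus of $Y_\lambda$ over $F_1$, for a fixed $\lambda \gg 0$. By Lemma \ref{exist} and
Theorem \ref{rational}, $Y$ is geometrically integral and has a point over each $K'$. By (P2) it has points over
all patches of some model. By Theorem \ref{rational} again, after replacing $Y$ by $Y \times \bA^a$ there are
nonempty charts $\phi_V$ and $\phi_p$ over the fields $F_V$ and $F_p$. Put $\psi_\wp = \phi_p^{-1} \phi_V$.

\textit{Normalizing the charts.} After translating the coordinates of $\phi_V$, the origin lies in the domain of
$\phi_V$ and is mapped into the images of all adjacent $\phi_p$. By density of $F_p$, a linear change of the
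coordinates of $\phi_p$ makes $d\psi_\wp(0)$ congruent to the identity modulo $\pi R_\wp$ for all branches at $p$.
Then for large $n$ the map $x \mapsto \pi^{-n}(\psi_\wp(\pi^n x) - \psi_\wp(0))$ is defined on $R_\wp^b$. It is
given there by a power series over $R_\wp$, with coefficients tending to zero, which is congruent to $x$ modulo
$\pi$. By density again, a translation of the coordinates of $\phi_p$ makes $\psi_\wp(0)$ divisible by
$\pi^{n+1}$. After rescaling all coordinates by $\pi^n$ we have
$$
\psi_\wp(x) = x + \pi \theta_\wp(x) \qquad \textrm{on } R_\wp^b,
$$
where $\theta_\wp$ is a power series over $R_\wp$ with coefficients tending to zero.

\textit{Patching.} Choose an effective Cartier divisor $D$ on $\mathcal{C}_0$, supported at the points $p$, with
$H^1(\mathcal{C}_0, \cO(D)) = 0$. Lift its local equations to $g_p \in R_p$; they are units in the $R_\wp$. The
difference map
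$$
\prod_V R_V \times \prod_p g_p^{-1} R_p \to \prod_\wp R_\wp
$$
is surjective modulo $\pi$, since its cokernel there is $H^1(\mathcal{C}_0, \cO(D))$. Starting from zero, the
successive approximation of Proposition \ref{patch} gives $x_V \in R_V^b$ and $x_p \in g_p^{-1}R_p^b$ with
$\psi_\wp(x_V) = x_p$ for all $\wp$. The points $\phi_V(x_V) \in Y(F_V)$ and $\phi_p(x_p) \in Y(F_p)$ agree over
the $F_\wp$. They lie over a single point of the scheme $Y$, so they come from a point of $Y(F_1)$. Thus $P$ has
a $B$-reduction on $C$, and it is trivial over $F$. $\square$

\section{Remarks on other groups and higher dimensions.}

Theorems \ref{main} and \ref{hensel} need both simple connectedness and the bound on the dimension. We use a
theorem of Gabber, cf. the appendix to \cite{CT}. It says that if $E_1, \ldots, E_n$ are complex elliptic curves
with algebraically independent $j$-invariants and $\chi_i \in H^1(E_i, \bZ/2)$ are nonzero, then
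$\chi_1 \cup \ldots \cup \chi_n$ is nonzero over the function field of $\prod E_i$.

Let $n = 2$ or $3$, and let $X \to S$ be the product of $n$ copies of the universal elliptic curve with level 4
structure over $\overline{\mathbb{Q}}$. Choose a closed point of $S$ at which there is an isogeny $E_1 \to E_2$ of
degree 2, and let $A$ be the henselization there. The isogeny has rank one on $H^1$ modulo 2, so its class in
$H^1(E_1, \bZ/2) \otimes H^1(E_2, \bZ/2)$ has the form $\chi_1 \otimes \chi_2$. For $n = 3$ choose also any
$\chi_3 \neq 0$. These classes extend over $A$. Through the standard subgroups $(\bZ/2)^2 \subset PGL_2$ and
$(\bZ/2)^3 \subset G_2$ they define torsors on $X_A$, namely the quaternion algebra $(\chi_1, \chi_2)$ and the
octonion algebra $(\chi_1, \chi_2, \chi_3)$.

On the closed fiber $\chi_1 \cup \chi_2$ is the class of a line bundle, so both torsors are trivial at every point
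of that fiber. By Gabber's theorem they are nontrivial over the function field of the geometric generic fiber.
Hence both theorems fail for $PGL_2$ on a smooth relative surface, and for the simply connected group $G_2$ on a
smooth family of threefolds.

\end{document}
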